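\documentclass[a4paper]{amsart}
\usepackage{amssymb,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{propA}{Proposition}
\renewcommand{\thepropA}{\Alph{propA}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}\newcommand{\cV}{\mathcal V}\newcommand{\OC}{\mathcal{OC}}
\newcommand{\R}{\mathbb R}\newcommand{\N}{\mathbb N}\newcommand{\one}{\mathbf 1}
\newcommand{\pf}{\partial_{\mathrm{free}}}\newcommand{\op}{\mathrm{op}}
\newcommand{\ori}{\mathrm{or}}\newcommand{\id}{\mathrm{id}}\newcommand{\ev}{\mathrm{ev}}
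\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\Map}{Map}\DeclareMathOperator{\Fun}{Fun}\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\PSh}{PSh}\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Un}{Un}\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\HH}{HH}\DeclareMathOperator{\Bord}{Bord}\DeclareMathOperator{\Disk}{Disk}

\title[Extending open TFTs to all bordisms]{Open TFTs of any dimension extend to closed manifolds, and a unit extends them to all bordisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an open topological field theory of any dimension $d\ge2$, valued in a symmetric monoidal $\infty$-category with suitable colimits, has an initial open-closed extension. Any tangential structure refining an orientation, and any space of boundary conditions, is allowed. We then determine which open-closed theories extend to the whole bordism category, closed $d$-manifolds included. This happens exactly when the pairing on the value of the sphere is non-degenerate, and the space of extensions is then contractible. For oriented surfaces the initial extension is the Hochschild homology theory of Barkan, Steinebrunner and Zhang. We show that it extends to all surfaces if and only if the algebra assigned to the interval is smooth.
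\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\cV$ be a symmetric monoidal $\infty$-category whose geometric realizations exist and are preserved by the tensor product in each variable. An open $2$-dimensional topological field theory $F$ with values in $\cV$ assigns an $\mathrm E_1$-algebra $A$ to the interval. Barkan, Steinebrunner and Zhang \cite{BSZ} proved that $F$ has an initial open-closed extension $i_!F$, which sends the circle to the Hochschild homology $\HH(A)$. This extension is defined only on surfaces in which every component has incoming or free boundary. It has no value on the disk $\emptyset\to S^1$ or on closed surfaces, and they point out that in general it cannot have one, because $\HH(A)$ need not be dualizable.

In this paper we remove the restriction on the dimension, and we find exactly when the restriction on the bordisms can be removed. For surfaces the answer is a classical finiteness condition. Recall that $A$ is \emph{smooth} if it is dualizable as a module over $A\otimes A^\op$.

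\begin{thm}\label{thm:smooth}
For an open oriented $2$-dimensional field theory $F$ with $A=F(D^1)$, the following are equivalent.
\begin{enumerate}
\item[(a)] $i_!F$ extends to a symmetric monoidal functor on the category $\Bord_2^\partial$ of all oriented open-closed surfaces.
\item[(b)] The Mukai pairing $\HH(A)\otimes\HH(A)\to\one$, which is the value of $i_!F$ on the annulus, is non-degenerate.
\item[(c)] $A$ is smooth.
\end{enumerate}
In this case the space of extensions is contractible. In particular there are coherent operations
\[
B\mathrm{Diff}_\partial(\Sigma_{g,i+j})\longrightarrow \Map_\cV\big(\HH(A)^{\otimes i},\HH(A)^{\otimes j}\big)
\]
for all $g,i,j\ge0$, including $i=0$ and $i=j=0$.
\end{thm}

\begin{rem}
The operations with $i>0$ are due to Costello \cite{Cos} in characteristic zero, to Wahl--Westerland \cite{WW} over $\mathbb Z$, and to \cite{BSZ} in general. For dg algebras over a field, Shklyarov \cite{Shk} proved that smooth proper algebras have a non-degenerate Mukai pairing. The implication (c)$\Rightarrow$(a) is predicted by the cobordism hypothesis \cite[\S4.2]{Lur}, which we do not use. Field theories on all surfaces were constructed from strongly separable algebras in \cite{LP07} and from pivotal finite tensor categories in \cite{MW24}.
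\end{rem}

\begin{example}
Open theories in vector spaces over a field $k$ are symmetric Frobenius algebras \cite{LP08}, and here smooth means separable. For $A=k[x]/(x^2)$ the space $\HH(A)=A/[A,A]$ is dualizable, yet $i_!F$ does not extend. So dualizability of $\HH(A)$ is not the only obstruction.
\end{example}

\subsubsection*{Bordism categories and field theories}
Fix $d\ge2$ and a \emph{structure} $\theta$, consisting of a tangential structure refining an orientation together with spaces of boundary conditions (Definition~\ref{def:theta}). Examples are orientations, framings, spin structures, and orientations with a set of D-branes. Let $\cB$ be the symmetric monoidal $\infty$-category of compact $(d-1)$-dimensional $\theta$-manifolds with boundary and $\theta$-bordisms with corners. The part of the boundary of a bordism $W$ that is neither incoming nor outgoing is its \emph{free boundary} $\pf W$.

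\begin{defn}
The \emph{open-closed category} $\OC\subset\cB$ has all objects, and those bordisms in which every component meets the incoming or the free boundary. The \emph{open category} is the full subcategory $i\colon\cO\subset\OC$ on the manifolds with no closed component.
\end{defn}

For oriented surfaces these are the categories of \cite{BSZ}. Every $M\in\cB$ has a dual $\overline M$, and the evaluation $\ev\colon\overline M\sqcup M\to\emptyset$, a bent cylinder, lies in $\OC$. A $\theta$-disk $D\colon\emptyset\to\partial D$ does not lie in $\OC$, but its transpose $D^\vee\colon\overline{\partial D}\to\emptyset$ does.

\begin{thm}[Main theorem]\label{thm:main}
Let $d\ge 2$, let $\theta$ be any structure, and let $\cV$ be a symmetric monoidal $\infty$-category.
\begin{enumerate}
\item Suppose that $\cV$ has geometric realizations and colimits indexed by the spaces of boundary conditions, and that $\otimes$ preserves them in each variable. Then the restriction $i^*\colon\Fun^\otimes(\OC,\cV)\to\Fun^\otimes(\cO,\cV)$ has a fully faithful left adjoint $i_!$. The theory $i_!F$ is the unique extension $Z$ of $F$ for which the canonical map
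\begin{equation}\label{eq:formula}
\colim_{[p]\in\Delta^\op}\ \colim_{\lambda\in\Lambda_M^{p+1}}F(M_p,\lambda)\longrightarrow Z(M)
\end{equation}
is an equivalence for every closed connected $M$. Here $M_p$ is the complement of $p+1$ open disks in $M$, and $\Lambda_M$ is the space of boundary conditions at a point of $M$.
\item With no assumption on $\cV$, the following are equivalent for a symmetric monoidal functor $Z\colon\OC\to\cV$.
\begin{enumerate}
\item[(a)] $Z$ extends to a symmetric monoidal functor $\cB\to\cV$.
\item[(b)] For every $\theta$-disk $D$, the pairing $Z(\ev)\colon Z(\overline{\partial D})\otimes Z(\partial D)\to\one$ is non-degenerate.
\item[(c)] For every $\theta$-disk $D$ there is a morphism $v_D\colon\one\to Z(\partial D)$ with $Z(\ev)\circ(\id\otimes v_D)\simeq Z(D^\vee)$.
\end{enumerate}
If these hold, the space of extensions of $Z$ is contractible.
\end{enumerate}
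\end{thm}

For oriented surfaces with a single boundary condition, part (1) is the main theorem of \cite{BSZ}. The version with D-branes is anticipated in their introduction. Part (2) is the step beyond $\OC$, and it applies to every open-closed theory, initial or not. Condition (c) involves only the homotopy category of $\cV$. For oriented theories it says that the non-unital algebra $Z(S^{d-1})$ has a unit there (Remark~\ref{rem:unit}). This one equation produces all the missing operations and all their coherences.

\subsubsection*{Density}
In dimension $2$, the density of $\cO$ in $\OC$ is deduced in \cite{BSZ} with the help of embedding calculus. That tool is not needed, and the result holds in every dimension.

\begin{thm}\label{thm:dense}
For oriented bordisms of any dimension $d\ge2$, the restricted Yoneda embedding $Y\colon\OC\to\PSh(\cO)$ is fully faithful.
\end{thm}

\subsubsection*{Related work}
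\begin{enumerate}
\item[a.] \emph{Initial extensions.} Our proof of part (1) follows the plan of \cite{BSZ}: describe slices by embeddings, find a final diagram in each slice, and form an operadic Kan extension. For $d=2$ we use their analysis of arc complexes. For $d\ge3$ we use a general position argument of Galatius--Randal-Williams \cite{GRW}. Bianchi--Zhang \cite{BZ} adapted \cite{BSZ} to graph cobordisms, and M\"uller--Woike \cite{MW26} construct related open-closed modular functors in a bicategorical setting.
\item[b.] \emph{The last handle.} Lurie \cite[\S3.4]{Lur} sketches how fully extended bordism categories are built one handle index at a time. For targets that are $1$- or $2$-categories, extensions of non-compact theories have been obtained from presentations by generators and relations \cite{CGHP,Hai}; see also \cite{Oca} for $d=2$. Part (2) uses no such presentation. It rests on two known results: the contractibility of Ran spaces and Lurie's theorem on quasi-units \cite{HA}.
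\item[c.] \emph{Calabi--Yau algebras.} Barkan and Steinebrunner have announced a theory of modular $\infty$-operads and a classification of open $2$-dimensional theories by $\mathrm E_1$-Calabi--Yau algebras (see \cite[\S1]{BSZ}). We neither use nor prove that classification. Combined with it, Theorem~\ref{thm:smooth} attaches a theory on all surfaces to every smooth $\mathrm E_1$-Calabi--Yau algebra.
\end{enumerate}

\section{The bordism category and its slices}

\subsection{Structures}
All manifolds are smooth and oriented. We write $\cB^\ori$ for the $\infty$-category $\Bord_d^\partial$ of \cite[\S2.1]{BSZ}. It is associated with a Segal space whose $n$-simplices are bordisms divided into $n$ pieces by walls.

\begin{defn}\label{def:theta}
A \emph{structure} $\theta$ is a pair of maps of spaces
\[
B\to B\mathrm{SO}(d),\qquad B^\partial\to B\times_{B\mathrm{SO}(d)}B\mathrm{SO}(d-1).
\]
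The fibres of the second map are the \emph{spaces of boundary conditions}. A $\theta$-structure on a bordism $W$ is a lift of its tangent classifier to $B$, together with a compatible lift of the tangent classifier of $\pf W$ to $B^\partial$. A $\theta$-structure on an object $M$ is one on $M\times\R$.
\end{defn}

Structures can be glued along walls, so walled bordisms with $\theta$-structure again form a Segal space. Its associated $\infty$-category is $\cB$, which is symmetric monoidal under disjoint union. When both maps are equivalences we recover $\cB^\ori$, and we call this \emph{the oriented case}. We write $\cB(M,N)$ for mapping spaces, and similarly in other categories.

\subsection{Slices}
For bordisms $W,W'$ out of $M$, let $\Emb_M(W,W')$ be the space of embeddings $W\to W'$ that are the identity on $M$ and send free boundary to free boundary. The outgoing boundary of $W$ is required to avoid that of $W'$ and to be transverse to $\pf W'$.

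\begin{thm}[{\cite[\S2.2 and Appendix A]{BSZ}}]\label{thm:slice}
The slice $\cB^\ori_{M/}$ is equivalent to the $\infty$-category of bordisms out of $M$ with mapping spaces $\Emb_M(W,W')$. An embedding corresponds to its complementary bordism. The equivalence is symmetric monoidal if $M=\emptyset$. Reversing bordisms gives the same description of $(\cB^\ori_{/M})^\op$.
\end{thm}

\begin{lem}\label{lem:fib}
For $M\in\cB$, the forgetful functor $\cB_{M/}\to\cB^\ori_{M/}$ is a right fibration and $\cB_{/M}\to\cB^\ori_{/M}$ is a left fibration. In both cases the fibre over $W$ is the space of $\theta$-structures on $W$ extending the given one on $M$.
\end{lem}

\begin{proof}
For any Segal space $X_\bullet$, the slice under $x\in X_0$ is associated with the fibre of $X_{1+\bullet}\to X_0$ over $x$ \cite[Appendix A]{BSZ}. In our case an $n$-simplex of this fibre is a chain $W_0\subset\dots\subset W_n$ of bordisms out of $M$. Its lifts to the structured version are the structures on $W_n$ relative to $M$. So the forgetful map is a right fibration of Segal spaces with the stated fibres. Right fibrations over a Segal space are the same as right fibrations over its completion \cite{Boa}. The second statement is dual.
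\end{proof}

Throughout we use the parametrized uniqueness of collars and tubular neighbourhoods \cite{Cerf}.

\section{Preliminaries and outline of the proof}

\subsection{Kan extensions}
For a full subcategory $i\colon\cA\subset\cA'$ and $x\in\cA'$, put $\cA_{/x}=\cA\times_{\cA'}\cA'_{/x}$. Let $Y\colon\cA'\to\PSh(\cA)$ be the restricted Yoneda embedding.

\begin{lem}[{\cite[Lemma 7.1, Theorem 7.6, Lemma 7.7]{BSZ}}]\label{lem:kan}\leavevmode
\begin{enumerate}
\item[(i)] A diagram $k\mapsto(a_k\to x)$ in $\cA_{/x}$ is final if $\colim_kY(a_k)\to Y(x)$ is an equivalence.
\item[(ii)] Suppose that $i$ is symmetric monoidal and that $\cA_{/x}\times\cA_{/y}\to\cA_{/x\otimes y}$ is final for all $x,y$. Suppose that $\cV$ has colimits of the shapes $\cA_{/x}$ and that $\otimes$ preserves them in each variable. Then pointwise left Kan extension defines a fully faithful left adjoint to $i^*\colon\Fun^\otimes(\cA',\cV)\to\Fun^\otimes(\cA,\cV)$.
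\end{enumerate}
\end{lem}

\subsection{Adjoining units}
All functors in this subsection are symmetric monoidal, and all categories other than $\cV$ are small. Given $\cC\to\cC'$ and $Z\colon\cC\to\cV$, let $\Ext_{\cC'}(Z)$ be the space of symmetric monoidal extensions of $Z$ to $\cC'$. Given $\phi\colon\cK\to\cC$, let $\Un_\cK(Z)$ be the space of monoidal transformations from the constant functor $\one$ to $Z\phi$.

\begin{lem}\label{lem:free}
There are an essentially surjective functor $\cC\to\cC[\cK]$ and a monoidal transformation $u\colon\one\to\phi$ in $\cC[\cK]$ with the following properties.
\begin{enumerate}
\item[(i)] Evaluation on $u$ is an equivalence $\Ext_{\cC[\cK]}(Z)\simeq\Un_\cK(Z)$ for every $Z\colon\cC\to\cV$.
\item[(ii)] The maps $f\mapsto f\circ(\id_M\otimes u_U)$ induce an equivalence
\[
\colim_{U\in\cK^\op}\cC(M\otimes\phi U,N)\simeq\cC[\cK](M,N).
\]
\end{enumerate}
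\end{lem}

\begin{proof}
Give $\cP=\Fun(\cC,\cS)$ the Day convolution, and let $y\colon\cC^\op\to\cP$ be the Yoneda embedding. The colimit $R=\colim_{\cK^\op}y\phi$ is a commutative algebra, as the operadic left Kan extension along $\cK^\op\to *$. Let $\cC[\cK]^\op\subset\Mod_R(\cP)$ be the full subcategory on the modules $R\otimes yM$. The cocone $y\phi\to R$ defines $u$. We have $\cC[\cK](M,N)=(R\otimes yM)(N)$, which gives (ii).

The modules $R\otimes yM$ corepresent the evaluation functors, which preserve colimits and are jointly conservative. Hence $\Mod_R(\cP)\simeq\Fun(\cC[\cK],\cS)$ as symmetric monoidal categories. For (i) we may replace $\cV$ by a small full subcategory containing the image of $Z$. Let $g\colon\cP\to\mathcal W=\Fun(\cV,\cS)$ be the colimit-preserving functor induced by $Z$. Extensions of $Z$ are the same as colimit-preserving extensions of $g$ to $\Mod_R(\cP)$, since any of the latter sends each $R\otimes yM$ to a corepresentable functor. By base change these are the maps $\Mod_{gR}(\mathcal W)\to\mathcal W$ under $\mathcal W$. By \cite[Corollary 4.8.5.21]{HA} they are the algebra maps $gR\to\one$. By the universal property of $R$, these form the space $\Un_\cK(Z)$.
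\end{proof}

\begin{lem}\label{lem:tel}
Let $q\colon\cA\to\cC'$ be essentially surjective. Suppose given, for each $M\in\cA$, an endomorphism $e_M$ and a homotopy $q(e_M)\simeq\id$. Assume that the fibres of all the maps $\cA(M,N)\to\cC'(qM,qN)$ are discrete and non-empty. Assume also that precomposition with $e_M$ is constant on each fibre for all $M,N$, or that postcomposition with $e_N$ is constant on each fibre for all $M,N$.

Then, for $G\colon\cA\to\cV$, the space $\Ext_{\cC'}(G)$ is contractible if $G$ inverts every $e_M$, and is empty otherwise.
\end{lem}

\begin{proof}
The two cases are dual, so consider precomposition. The telescope of a constant self-map of a non-empty set is a point. Thus in $\Fun(\cA,\cS)$ we have
\[
\colim\big(\cA(M,-)\xrightarrow{e_M^*}\cA(M,-)\xrightarrow{e_M^*}\cdots\big)\simeq\cC'(qM,q-).
\]
Let $\ell\colon\cA\to\cA[e^{-1}]$ be the localization at the $e_M$. The telescope shows that $\cA(M,-)\to\cC'(qM,q-)$ is inverted by $\ell_!$. Its target inverts every $e_N$, so the target is $\ell^*\ell_!\cA(M,-)=\cA[e^{-1}](M,-)$. Therefore $\cA[e^{-1}]\to\cC'$ is an equivalence. The class of morphisms inverted by $q$ is closed under tensoring with objects, so $q$ is also a symmetric monoidal localization \cite[Proposition 4.1.7.4]{HA}.
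\end{proof}

\subsection{Outline of the proof}\label{sec:outline}
Each part of the main theorem reduces to one computation of a colimit. For part (1), we resolve a closed manifold by puncturing it.

\begin{propA}\label{propA}
In the oriented case, let $M\in\OC$ be closed and connected. There is an augmented simplicial object $M_\bullet\to M$ in $\OC$, with $M_p$ the complement of $p+1$ open disks, such that
\[
|\OC(N,M_\bullet\sqcup M')|\longrightarrow\OC(N,M\sqcup M')
\]
is an equivalence for all $N\in\cO$ and $M'\in\OC$.
\end{propA}

For part (2), we adjoin the missing disks freely by Lemma~\ref{lem:free} and compare the result with $\cB$ by Lemma~\ref{lem:tel}. To treat the free boundary we adjoin its collars along with the disks.

Let $\cM=\cB_{\emptyset/}$, and let $\partial\colon\cM\to\cB$ take the outgoing boundary. A \emph{disk} in $\cM$ is $D^d$ with all of its boundary outgoing. For a compact $(d-1)$-manifold $K$, the \emph{collar} $L(K)$ is $K\times[0,1]$ with $K\times\{0\}$ free and the rest of the boundary outgoing, the corners in $K\times\{1\}$ being smoothed. We define symmetric monoidal subcategories
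\[
\cD\subset\cE\subset\cE^u\subset\cM
\]
as follows. The full subcategory $\cE^u$ consists of the finite disjoint unions of disks and collars, with arbitrary $\theta$-structures. The wide subcategory $\cE$ has the embeddings whose image meets every disk component of the target. Finally $\cD\subset\cE$ is full on the unions of disks.

Embedded disks can be made small, and embedded collars thin, by an isotopy. Since $d\ge2$, it follows that \emph{removing an object of $\cE^u$ from a bordism does not change its set of components}. In particular $\partial$ restricts to a functor $\cE\to\OC$.

For $W\colon M\to N$ and $U\in\cM$, let $\Emb(U,W)$ be the fibre over $W$ of the map
\begin{equation}\label{eq:glue}
\cB(M\sqcup\partial U,N)\longrightarrow\cB(M,N)
\end{equation}
that glues in $U$. By duality it equals $\cM(U,W)$, naturally in $U$, where $W$ is read as a bordism $\emptyset\to\overline M\sqcup N$. So it is the space of $\theta$-embeddings of $U$ in $W$.

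\begin{propA}\label{propB}
For every bordism $W$, recording which components of $W$ meet $U$ gives equivalences with discrete sets
\begin{align*}
\colim_{U\in\cD^\op}\Emb(U,W)&\simeq\{\text{sets of components of }W\},\\
\colim_{U\in\cE^\op}\Emb(U,W)&\simeq\{\text{sets of components of }W\text{ without free boundary}\}.
\end{align*}
\end{propA}

Thus the free construction yields bordisms in which some components are marked. Inverting the marked cylinders will remove the markings.

\section{Proposition A: arcs}\label{sec:A}

In this section we are in the oriented case, and $M$ is a closed connected $(d-1)$-manifold.

\subsection{The punctured bar construction}
Let $\Disk_{/M}$ be the $\infty$-category of finite disjoint unions $D$ of copies of $\R^{d-1}$ with an embedding in $M$. For $W\in\cB_{/M}$, consider the space of neat embeddings $D\times[0,1]\to W$ that send $D\times\{1\}$ into $M$ and $D\times\{0\}$ into the interior of $\pf W$. Let $X(D,W)$ be the homotopy fibre of its restriction map to $\Emb(D,M)$. Composition of embeddings and Theorem~\ref{thm:slice} make this a functor
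\[
X\colon(\Disk_{/M})^\op\times(\cB_{/M})^\op\longrightarrow\cS.
\]

Passing to the cores of the tubes identifies $X(D,W)$ with the space of tuples of disjoint neat arcs from the centres of $D$ to $\pf W$. Indeed, a tubular neighbourhood of an arc that is prescribed at one end is a contractible choice.

After an isotopy, the closure of $D$ is a disjoint union of closed disks in $M$. Let $C_D\colon M\setminus D\to M$ be the cylinder $M\times[0,1]$ in which these disks of $M\times\{0\}$ are declared free, with the corners adjusted accordingly. This bordism shrinks by an isotopy of embeddings into the union of a collar of $M$ and tubes around the vertical arcs. So restriction to the vertical tubes is an equivalence
\[
\Emb_M(C_D,W)\simeq X(D,W).
\]
That is, $C_D$ represents $X(D,-)$. By the Yoneda lemma, $D\mapsto C_D$ is a functor $(\Disk_{/M})^\op\to\cB_{/M}$.

The $\infty$-category of non-empty finite unions of intervals in $\R$ is equivalent to $\Delta$ by taking $\pi_0$. The product with $\R^{d-2}$ and a chart $\R^{d-1}\subset M$ therefore give a functor $\Delta\to\Disk_{/M}$. We obtain a simplicial object $C_\bullet\colon M_\bullet\to M$ of $\cB_{/M}$, and a simplicial space $X_\bullet(W)=\Emb_M(C_\bullet,W)$.

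\begin{lem}\label{lem:full}
A bordism $V\colon N\to M_p\sqcup M'$ lies in $\OC$ if and only if $(C_p\sqcup\id_{M'})\circ V$ does.
\end{lem}

\begin{proof}
One direction holds because $C_p$ lies in $\OC$. For the other, every component of $M_p$ has boundary, so a component of $V$ that meets $M_p$ has free boundary. Every other component of $V$ is a component of the composite.
\end{proof}

In particular the structure maps of $M_\bullet$ lie in $\cO$.

\subsection{Contractibility}
Let $Q$ be the poset of non-empty finite subsets of $\N$. The functor $Q\to\Delta$, which regards a subset as an ordered set, is initial. To see this, note that its comma category over $[n]$ is the face poset of a simplicial complex on the vertex set $\N\times[n]$. The simplices are the chains that increase strictly in the first coordinate and weakly in the second. Any finite subcomplex lies in the star of $(i,n)$ for large $i$, so the complex is contractible.

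The composite $Q\to\Delta\to\Disk_{/M}$ has a strict model. Put $D_i=(i,i+\frac12)\times\R^{d-2}\subset M$, with centre $x_i$, and send $S$ to $D_S=\bigsqcup_{i\in S}D_i$.

\begin{lem}\label{lem:arcs}
If the component of $W$ containing $M$ has free boundary, then $|X_\bullet(W)|$ is contractible.
\end{lem}

\begin{proof}
Let $d=2$. By \cite[\S5.1]{BSZ}, the space of $p+1$ disjoint arcs from given points of $M$ to $\pf W$ has contractible components. Sliding the initial points together identifies its set of components with the $p$-simplices of the arc complex $\mathrm{Arc}(W;\pf)$. The face maps forget an arc on both sides. This complex is contractible by \cite[\S6.2]{BSZ}, which rests on Hatcher's theorem \cite{Hat}.

Let $d\ge3$. Since $Q\to\Delta$ is initial, $|X_\bullet(W)|=\colim_{S\in Q^\op}X(D_S,W)$. This colimit is the realization of the following semi-simplicial space $T_\bullet$. A point of $T_0$ is a pair $(i,\gamma)$, where $i\in\N$ and $\gamma$ is a neat arc from $x_i$ to $\pf W$. The space $T_p\subset T_0^{p+1}$ is the open subset of tuples with $i_0<\dots<i_p$ and pairwise disjoint arcs.

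Membership in $T_p$ is tested on pairs, so $T_\bullet$ is a topological flag complex. By \cite[Theorem 6.2]{GRW}, applied over a point, such a complex is weakly contractible if $T_0\ne\emptyset$ and if, for any $w_1,\dots,w_n\in T_0$, there is a $w\in T_0$ with $(w_k,w)\in T_1$ for all $k$. Choose $i$ larger than the indices of the $w_k$. By hypothesis there is a path from $x_i$ to $\pf W$. As $d\ge3$, a generic such path is a neat embedded arc that misses the given arcs. This verifies both conditions.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propA}]
Fix $W\in\OC(N,M\sqcup M')$. Every component of $N$ has boundary, so every component of $W$ has free boundary. By Lemma~\ref{lem:full}, the fibre of $\OC(N,M_p\sqcup M')$ over $W$ may be computed in $\cB$. Use duality to read $W$ as a bordism $N\sqcup\overline{M'}\to M$. The fibre is then $X_p(W)$, naturally in $[p]$. Realization commutes with taking fibres over a fixed base, so Lemma~\ref{lem:arcs} finishes the proof.
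\end{proof}

\section{Proposition B: disks and collars}

\subsection{Proof of Proposition~\ref{propB}}
We use two results from \cite{HA}.

The first is the Seifert--van Kampen theorem \cite[Theorem A.3.1]{HA}. Let $V\mapsto X_V$ be a monotone map from a poset to the open subsets of a space $X$. If $\{V\mid x\in X_V\}$ is weakly contractible for every $x\in X$, then $\colim_VX_V\simeq X$ in $\cS$.

The second is that the Ran space of non-empty finite subsets of a connected manifold is weakly contractible \cite[Theorem 5.5.1.6]{HA}. We also need the pointed version, for a connected manifold that may have corners: the space of finite subsets containing a given non-empty finite set is weakly contractible. Indeed, it is a path-connected topological monoid under union in which every element is idempotent. So $\alpha=\alpha\cdot\alpha$ in each of its homotopy groups.

\begin{proof}[Proof of Proposition~\ref{propB}]
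Let $\cK$ be $\cD$ or $\cE$. The colimit is the classifying space of $\cK\times_\cM\cM_{/W}$. By Lemma~\ref{lem:fib} this category does not depend on $\theta$, so we may work in the oriented case. Put $G=\emptyset$ if $\cK=\cD$, and $G=\pf W$ if $\cK=\cE$. Write $\mathring W$ for the interior of $W$.

Let $P$ be the poset of open subsets $V\subset W$ that are the disjoint union of an open collar of $G$ and finitely many open disks in $\mathring W$. We set $V\le V'$ if $V\subset V'$ and $V$ meets every disk of $V'$. Say that a subset of $W$ \emph{fills} $V$ if it is contained in $V$ and meets every disk of $V$. For a finite set $S\subset\mathring W\cup G$, the poset
\[
P_S=\{V\in P\mid S\text{ fills }V\}
\]
is cofiltered. A lower bound for finitely many of its elements is given by a thin collar together with small disks around the points of $S\cap\mathring W$.

Let $\Emb'(U,V)\subset\Emb(U,W)$ be the subspace of embeddings whose image fills $V$. It is covariant in $V\in P$. It is also contravariant in $U\in\cK$: only disks of $U$ can lie in a disk of $V$, and a morphism of $\cK$ meets every disk of its target.

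\emph{Step 1: $\colim_{V\in P}\Emb'(U,V)\simeq\Emb(U,W)$.} Let $U$ consist of $L(K)$ and $k$ disks. Restrict an embedding to $K$ and take its $1$-jets at the centres of the disks. This gives an equivalence
\[
\Emb(U,W)\simeq\Emb(K,\operatorname{int}G)\times\mathrm{Conf}^{\mathrm{fr}}_k(\mathring W),
\]
where the last factor consists of configurations with an oriented frame at each point. In the same way, $\Emb'(U,V)$ is equivalent to the open subset where the configuration fills $V$. The Seifert--van Kampen theorem applies because each $P_S$ is cofiltered.

\emph{Step 2: $\colim_{U\in\cK^\op}\Emb'(U,V)\simeq *$.} Choose a closed disk in each disk of $V$, and a closed collar in $V$ on a slightly shrunken copy of $G$. Their union is an object $V_0\in\cK$. The description in Step 1 shows that $\cK(U,V_0)\to\Emb'(U,V)$ is an equivalence. The colimit of a representable presheaf is contractible.

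Interchanging colimits, Steps 1 and 2 give $\colim_{U}\Emb(U,W)\simeq|P|$.

\emph{Step 3: computing $|P|$.} Choose a finite set $S_0\subset G$ with one point in each component. Let $\mathcal R$ be the space of finite subsets of $\mathring W\cup G$ that contain $S_0$, with the topology of the Hausdorff metric. If $S_0$ is empty, the empty subset is an isolated point. The subsets that fill $V$ form an open set $\mathcal R_V\subset\mathcal R$. It is a product of Ran spaces of disks and pointed Ran spaces of the components of the collar, so it is weakly contractible. Applying Seifert--van Kampen again, with the same posets $P_S$, gives $|P|\simeq\mathcal R$.

Finally, $\mathcal R$ is a product over the components of $W$. A component that meets $G$ contributes a pointed Ran space. Any other component contributes the disjoint union of a Ran space and the point $\emptyset$. The equivalences above preserve the information of which of these latter components are met.
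\end{proof}

\subsection{Two localizations}
For $M\in\cB$, choose $D_M\subset M\times[0,1]$ consisting of one interior disk in each component, with the induced structure. Its complement is a morphism
\[
m_M\colon M\sqcup\partial D_M\longrightarrow M
\]
of $\OC$. For $V\in\cE$, attaching this cylinder to $\partial V$ gives an embedding $\widetilde m_V\colon V\sqcup D_{\partial V}\to V$ in $\cE$, with $\partial\widetilde m_V=m_{\partial V}$.

Let $Z\colon\OC\to\cV$ be symmetric monoidal. We form $\Un_\cE(Z)$ and $\Un_\cD(Z)$ with respect to the functor $\partial$. For $u$ in either space, put
\[
e^u_M=Z(m_M)\circ(\id\otimes u_{D_M})\colon Z(M)\longrightarrow Z(M).
\]

The unit $\emptyset$ is initial in $\cE^u$. Hence there is a canonical monoidal transformation from the constant functor $\emptyset$ to the identity of $\cE^u$. Evaluating extensions on it, and restricting, gives maps
\begin{equation}\label{eq:chain}
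\Ext_\cB(Z)\longrightarrow\Ext_{\cE^u}(Z\partial|_\cE)\longrightarrow\Un_\cE(Z)\longrightarrow\Un_\cD(Z).
\end{equation}

\begin{cor}\label{cor:loc}\leavevmode
\begin{enumerate}
\item[(i)] The map $\Ext_\cB(Z)\to\Un_\cE(Z)$ is an equivalence onto the components on which $e^u_M$ is invertible for all $M\in\OC$.
\item[(ii)] The map $\Ext_{\cE^u}(Z\partial|_\cE)\to\Un_\cD(Z)$ is an equivalence onto the components on which $e^u_{\partial V}$ is invertible for all $V\in\cE$.
\end{enumerate}
\end{cor}

\begin{proof}
By Lemma~\ref{lem:free}(i), the canonical transformation defines functors
\[
q\colon\OC[\cE]\to\cB,\qquad q'\colon\cE[\cD]\to\cE^u,
\]
both essentially surjective. Let $u$ now denote the universal transformation. Put $e_M=m_M\circ(\id\sqcup u_{D_M})$ and $e_V=\widetilde m_V\circ(\id\sqcup u_{D_{\partial V}})$. Filling the disks back in identifies $q(e_M)$ and $q'(e_V)$ with identities. It suffices to check the hypotheses of Lemma~\ref{lem:tel} for $q$ and $q'$.

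(i) By Lemma~\ref{lem:free}(ii), the fibre of $q$ over $W\colon M\to N$ is the colimit over $U\in\cE^\op$ of the space of embeddings $U\to W$ whose complement, as a bordism $M\sqcup\partial U\to N$, lies in $\OC$. Removing $U$ does not change the components. So the condition says that $U$ meets every component of $W$ that has neither free nor incoming boundary.

By Proposition~\ref{propB}, the fibre is therefore discrete. Its points are the sets of components without free boundary that include all such components disjoint from $M$. As $u$ is monoidal, precomposition with $e_M$ sends the class of $U\subset W$ to the class of $U\sqcup D_M$, with $D_M$ lying in a collar of $M$. This union meets every component without free boundary. So precomposition is constant on the fibre, and the fibre is non-empty.

(ii) Let $f\colon V\to V'$ be a morphism of $\cE^u$, with complement $W\colon\partial V\to\partial V'$. Since $\cM_{V/}=\cB_{\partial V/}$, the fibre of $\cE^u(V\sqcup U,V')\to\cE^u(V,V')$ over $f$ is the fibre $\Emb(U,W)$ of \eqref{eq:glue}. The embedding $V\sqcup U\to V'$ lies in $\cE$ exactly when $U$ meets every disk of $V'$ that $f$ misses.

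We have $\pi_0W=\pi_0V'$. By Proposition~\ref{propB}, the fibre of $q'$ over $f$ is the set of subsets of $\pi_0V'$ containing those disks. Every component of $V'$ has outgoing boundary, so postcomposition with $e_{V'}$ adds a disk in every component. It is thus constant, with value the subset $\pi_0V'$.
\end{proof}

\section{Proof of the main theorems}

\subsection{The initial extension}

\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
We start with the oriented case. For an arbitrary object $M$, define $M_\bullet$ by taking the simplicial object of Proposition~\ref{propA} on each closed component and the constant one on the other components. Apply that proposition to one closed component at a time. Since $\Delta^\op$ is sifted, we get
\begin{equation}\label{eq:res}
|Y(M_\bullet)|\simeq Y(M)\quad\text{in }\PSh(\cO).
\end{equation}
So $\Delta^\op\to\cO_{/M}$ is final by Lemma~\ref{lem:kan}(i). Consider
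\[
\Delta^\op\longrightarrow\cO_{/M}\times\cO_{/N}\xrightarrow{\ \sqcup\ }\cO_{/M\sqcup N}.
\]
The first functor is final by siftedness. The composite is final because it is the diagram $(M\sqcup N)_\bullet$. Hence the second functor is final.

Now let $\theta$ be arbitrary. Membership in $\cO$ and $\OC$ depends only on the underlying manifolds, so $\cO_{/M}\to\cO^\ori_{/M}$ is a left fibration by Lemma~\ref{lem:fib}. Final functors are stable under pullback along left fibrations \cite[Proposition 4.1.2.15]{HTT}. A structure on a disjoint union is a pair of structures. So the functor $\cO_{/M}\times\cO_{/N}\to\cO_{/M\sqcup N}$ is a pullback of its oriented version, and is final.

Pulling back $\Delta^\op\to\cO^\ori_{/M}$ likewise gives a final functor $\mathcal I_M\to\cO_{/M}$, where $\mathcal I_M\to\Delta^\op$ is a left fibration. For closed connected $M$, its fibre over $[p]$ is the space of structures on $C_p$ relative to $M$. The lift to $B$ extends uniquely over the cylinder, and it remains to choose a boundary condition on each of the $p+1$ free disks. So the fibre is $\Lambda_M^{p+1}$. For general $M$ it is the product of these spaces over the closed components.

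A colimit over $\mathcal I_M$ is the geometric realization of the colimits over the fibres. By hypothesis these exist in $\cV$ and are preserved by $\otimes$. Lemma~\ref{lem:kan}(ii) now provides $i_!$. For any extension $Z$ of $F$, the map \eqref{eq:formula} is the counit $i_!F\to Z$ evaluated at $M$. The counit is monoidal and is an equivalence on $\cO$. It is therefore an equivalence if and only if it is one on closed connected manifolds.
\end{proof}

\subsection{Extension to all bordisms}

\begin{proof}[Proof of Theorem~\ref{thm:main}(2)]
Symmetric monoidal functors preserve dualities, so (a) implies (b). If (b) holds, the pairing identifies maps $\one\to Z(\partial D)$ with maps $Z(\overline{\partial D})\to\one$, which gives (c). We assume (c) and show that $\Ext_\cB(Z)$ is contractible.

\emph{Step 1: the morphisms $v_D$ fill in disks.} Let $W\colon M\to N$ lie in $\OC$, and let $W^\circ\colon M\sqcup\partial D\to N$ be the complement of a $\theta$-embedding $D\to W$. We claim that
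\begin{equation}\label{eq:fill}
Z(W^\circ)\circ(\id\otimes v_D)\simeq Z(W).
\end{equation}
Declare the new boundary sphere to be outgoing. This gives a bordism $W'\colon M\to N\sqcup\overline{\partial D}$, which lies in $\OC$ because $W$ does. In $\OC$ we have
\[
W^\circ\simeq(\id_N\sqcup\ev)\circ(W'\sqcup\id_{\partial D}),\qquad W\simeq(\id_N\sqcup D^\vee)\circ W'.
\]
Applying $Z$ and using (c) proves \eqref{eq:fill}.

\emph{Step 2: they are coherent in a unique way on $\cD$.} The category $\cD$ is the symmetric monoidal envelope of the non-unital part of the operad $\mathrm E_B$ of little $\theta$-disks. So $X=Z\partial|_\cD$ is a non-unital $\mathrm E_B$-algebra, and $\Un_\cD(Z)$ is the space of non-unital algebra maps $\one\to X$.

An $\mathrm E_B$-algebra is a twisted family of $\mathrm E_d$-algebras parametrized by $B$ \cite[Remark 5.4.2.13]{HA}. The same holds without units. Indeed, the map from the family of operads to $\mathrm E_B$ is an approximation and an equivalence on colours. These properties persist after pullback to the non-unital suboperad, and such a map induces an equivalence on algebras \cite[\S\S2.3.3--2.3.4]{HA}. Writing $D_b$ for the disk at $b\in B$, and $X_b=Z(\partial D_b)$, we get
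\[
\Un_\cD(Z)\simeq\lim_{b\in B}\Map_{\mathrm E_d^{\mathrm{nu}}}(\one,X_b).
\]

By \eqref{eq:fill} for the cylinder on $\partial D_b$, the morphism $v_{D_b}$ is a \emph{quasi-unit} of $X_b$, that is, a two-sided unit in the homotopy category. Quasi-units are unique up to homotopy. Lurie proves that unital $\mathrm E_d$-algebras are equivalent to non-unital ones admitting a quasi-unit, with the maps that preserve quasi-units \cite[Theorem 5.4.4.5]{HA}. As $\one$ is the initial unital algebra, the algebra maps $\one\to X_b$ whose underlying morphism is a quasi-unit form a contractible space. Taking the limit over $B$, the subspace
\[
\Un'=\{u\in\Un_\cD(Z)\mid u_D\simeq v_D\text{ for every $\theta$-disk }D\}
\]
is contractible.

\emph{Step 3: $\Ext_{\cE^u}(Z\partial|_\cE)\simeq\Un'$.} If $u\in\Un'$, applying \eqref{eq:fill} to each disk of $D_M$ in turn gives
\begin{equation}\label{eq:eid}
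e^u_M\simeq\id\quad\text{for all }M.
\end{equation}
Conversely, let $u\in\Un_\cD(Z)$ and suppose that $e^u_{\partial D}$ is invertible. This map is right multiplication by $u_D$. We have $u_D\cdot u_D\simeq u_D$ because $u$ is an algebra map, and $v_D\cdot u_D\simeq u_D$ because $v_D$ is a quasi-unit. Hence $u_D\simeq v_D$. So $\Un'$ is exactly the union of components described in Corollary~\ref{cor:loc}(ii), and $\Ext_{\cE^u}(Z\partial|_\cE)$ is contractible.

\emph{Step 4: conclusion.} Let $\Un''\subset\Un_\cE(Z)$ be the union of the components on which all $e^u_M$ are invertible. By Step 3 and \eqref{eq:eid}, the second map of \eqref{eq:chain} lands in $\Un''$. We obtain
\[
\Ext_\cB(Z)\longrightarrow\Ext_{\cE^u}(Z\partial|_\cE)\longrightarrow\Un''.
\]
The composite is an equivalence by Corollary~\ref{cor:loc}(i). Thus $\Ext_\cB(Z)$ is a retract of a contractible space, and is contractible.
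\end{proof}

\begin{rem}\label{rem:unit}
Suppose that $B=B\mathrm{SO}(d)$, so that $\overline{S^{d-1}}\cong S^{d-1}$. Then $\ev$ is the product $m_{S^{d-1}}$ followed by $D^\vee$. So a unit for the algebra $Z(S^{d-1})$ in the homotopy category satisfies (c). The converse is Step 1.
\end{rem}

\subsection{Density}

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
It suffices to show that
\begin{equation}\label{eq:tot}
\OC(M,N)\longrightarrow\Tot\OC(M_\bullet,N)
\end{equation}
is an equivalence for all $M$ and $N$. Indeed, by \eqref{eq:res} and the Yoneda lemma, the target is $\Map(YM,YN)$.

As before we resolve one closed component at a time. A bordism out of $M\sqcup M'$ lies in $\OC$ if and only if its composite with $C_p\sqcup\id_{M'}$ does, so we may replace $\OC$ by $\cB$. By duality we may then move $M'$ to the target. We are left to show that $\cB(M,N)\simeq\Tot\cB(M_\bullet,N)$ for $M$ closed and connected.

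For finite $S\subset\N$ put $M_S=M\setminus D_S$, so that $M_\emptyset=M$. Since $Q\to\Delta$ is initial,
\[
\Tot\cB(M_\bullet,N)\simeq\lim_n\ \lim_{\emptyset\ne S\subset\{0,\dots,n\}}\cB(M_S,N).
\]
It is enough to show that the cube $S\mapsto\cB(M_S,N)$, for $S\subset\{0,\dots,n\}$, is cartesian when $n\ge1$. We show that all of its square faces are cartesian.

Let $T=S\sqcup\{i,j\}$ and fix $W\colon M_T\to N$. For $S\subset S'\subset T$, the bordism $M_T\to M_{S'}$ is a collar on the union of its incoming boundary $M_T$ and the free disks $\overline D_k$ with $k\in T\setminus S'$. By Theorem~\ref{thm:slice} and uniqueness of collars, the fibre of $\cB(M_{S'},N)\to\cB(M_T,N)$ over $W$ is the space of embeddings of these disks in $\pf W$ that extend the given embeddings of their boundaries. Inclusions among the sets $S'$ act by restricting embeddings.

Such an embedding of $\overline D_k$ has open and closed image. The image is therefore a component of $\pf W$, whose boundary is exactly $\partial\overline D_k$. So embeddings of $\overline D_i$ and $\overline D_j$ are automatically disjoint. The fibre for $S$ is thus the product of the fibres for $S\cup\{i\}$ and $S\cup\{j\}$, and the square is cartesian.
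\end{proof}

\section{Applications and examples}

\subsection{Smooth algebras}

\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
Let $Z=i_!F$. The equivalence of (a) and (b), and the uniqueness, are Theorem~\ref{thm:main}(2). We show that smoothness is equivalent to condition (c) of that theorem.

After enlarging the universe, $\cV$ embeds in a presentably symmetric monoidal $\infty$-category by a fully faithful symmetric monoidal functor that preserves geometric realizations \cite[Proposition 4.8.1.10]{HA}. This does not affect condition (c). It does not affect smoothness either, since we will see that the dual of $A$, if it exists, is $A$ itself. So assume that $\cV$ is presentably symmetric monoidal.

Put $E=A\otimes A^\op$, and write $A_\ell$ and $A_r$ for $A$ as a left and a right $E$-module. By \cite{BSZ} and \cite[Theorem 5.5.3.11]{HA},
\[
H:=Z(S^1)\simeq A_r\otimes_EA_\ell.
\]
Under this equivalence the bordism $w=C_0\colon D^1\to S^1$ gives the canonical map $A\to H$. Let $\tau\colon H\to\one$ be the value on the disk $S^1\to\emptyset$, and let $t=\tau\circ Z(w)$.

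\emph{Step 1: an algebraic pairing that detects smoothness.} The pairing $(a,b)\mapsto t(ab)$ is the value of $F$ on the evaluation of $D^1$. The coevaluation lies in $\cO$, so this pairing is non-degenerate. Hence $\tau$ induces equivalences of $E$-modules $A_r\simeq A_\ell^\vee$ and $A_\ell\simeq A_r^\vee$. Applying the resulting bimodule equivalence $A\simeq A^\vee$ in both factors gives $E\simeq E^\vee$ as $E$-bimodules. Therefore
\[
\Hom_E(A_\ell,E)\simeq\Hom_E(A_\ell,E^\vee)\simeq A_\ell^\vee\simeq A_r.
\]
The evaluation is an $E$-bimodule map $\sigma\colon A_\ell\otimes A_r\to E\simeq E^\vee$. It is the transpose of the action of $E$ on $A_\ell$ followed by the pairing with $A_r$.

The module $A_\ell$ is dualizable if and only if its identity lifts along the map
\[
\nu\colon H=A_r\otimes_EA_\ell\longrightarrow\Hom_E(A_\ell,A_\ell)
\]
induced by $\sigma$. Indeed, a dual must be $\Hom_E(A_\ell,E)$, and then the coevaluation is a lift. Conversely, a lift satisfies one triangle identity by definition, and the other follows from the universal property of $\Hom_E(A_\ell,E)$.

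Now $\Hom_E(A_\ell,A_\ell)\simeq\Hom_E(A_\ell,A_r^\vee)\simeq\Hom(H,\one)$. Under this equivalence the identity becomes $\tau$, and $\nu$ becomes the adjoint of
\[
\mu\colon H\otimes H\simeq A_r\otimes_E(A_\ell\otimes A_r)\otimes_EA_\ell\xrightarrow{\ \sigma\ }A_r\otimes_EA_\ell\xrightarrow{\ \tau\ }\one.
\]
So $A$ is smooth if and only if there is a $v\colon\one\to H$ with $\mu\circ(\id\otimes v)\simeq\tau$.

\emph{Step 2: $\mu$ is the value on the annulus.} The construction of $\mu$ uses only $A$, $\tau$, duals and relative tensor products. So it is preserved by the colimit-preserving symmetric monoidal functor $\PSh(\cO)\to\cV$ that extends $F$. This functor carries the initial extension $Y$ of the Yoneda embedding to $Z$. We may therefore assume that $Z=Y$. By Theorem~\ref{thm:dense}, we then have $\mu=Y(\Sigma)$ for some bordism $\Sigma\colon S^1\sqcup S^1\to\emptyset$.

To identify $\Sigma$ we compute its composite with $w\sqcup w$ in the homotopy category. Write composites of structure maps in element notation, with $\sum_ie_i\otimes e^i$ the copairing of $A$. The definition of $\sigma$ reads
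\[
\sigma(a,b)=\sum_{i,j}t(b\,e_i\,a\,e_j)\,e^i\otimes e^j.
\]
The canonical map $A\to H$ is given by either of $a\mapsto1\otimes a$ and $a\mapsto a\otimes1$. Hence $\Sigma\circ(w\sqcup w)$ is
\[
(a,b)\longmapsto\mu(1\otimes a,b\otimes1)=\sum_{i,j}t(b\,e_i\,a\,e_j)\,t(e^ie^j)=\sum_it(b\,e_i\,a\,e^i).
\]
This is the trace of $x\mapsto bxa$, the usual formula for the Mukai pairing. As a bordism it is a disk with four incoming intervals, two opposite ones being joined by a strip. That surface is an annulus.

Composing with $w\sqcup w$ only declares part of the boundary to be free, so $\Sigma$ is an annulus too. Its two boundary circles must be the two incoming circles. Thus $\Sigma\simeq\ev$, and the criterion of Step 1 is condition (c) of Theorem~\ref{thm:main}(2).
\end{proof}

\subsection{Closed field theories}
Take $B^\partial=\emptyset$. Then $\cB$ is the usual bordism category of closed $(d-1)$-manifolds with tangential structure $B$, and $\OC$ is its positive-boundary subcategory. Part (2) of the main theorem specializes as follows.

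\begin{cor}
For $d\ge2$ and any symmetric monoidal $\infty$-category $\cV$, restriction identifies the space of $d$-dimensional field theories in $\cV$ with the space of positive-boundary theories whose pairings on the spheres $\partial D$ are non-degenerate.
\end{cor}

If $\cV$ is a Picard $\infty$-groupoid, every pairing is non-degenerate. The classifying spaces of both bordism categories are group-like, because both contain the evaluations. So the corollary implies that the two classifying spaces are equivalent. This recovers a theorem of Galatius--Madsen--Tillmann--Weiss \cite[\S6]{GMTW} for these structures.

\subsection{Disks do not suffice in higher dimensions}
For $d=2$ the objects of $\cO$ are the unions of disks, and one might try to use only these in higher dimensions. Already for oriented $3$-manifolds, the resulting Kan extension is not monoidal.

To see this, apply it to the Yoneda embedding. Monoidality would imply that every $W\colon\emptyset\to M\sqcup M'$ in $\OC$ factors through a disjoint union $W_1\sqcup W_2$ of bordisms from unions of $2$-disks to $M$ and to $M'$. Let $W$ be $T^2\times[0,1]$ with an open ball removed, where the new sphere is free and the two tori are $M$ and $M'$. Then $W_1$ gives a homology in $T^2\times[0,1]$ from $M$ to a cycle supported on the ball and finitely many disjoint disks attached to it. That subspace is simply connected and $T^2\times[0,1]$ is aspherical, so the cycle is null-homologous. But $M$ is not null-homologous, a contradiction.

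\end{document}
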